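# The optimal rate of equidistribution of periodic points for endomorphisms of $\mathbb P^k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be any holomorphic endomorphism of $\mathbb P^k$ of degree $d\ge2$. We prove that its points of period $n$ equidistribute at the rate $O(d^{-\alpha n/2})$ against $C^\alpha$ functions, for $0<\alpha<2$, and at the rate $d^{-n+o(n)}$ against $C^2$ functions. All but $d^{(k-1)n+o(n)}$ of these points are repelling and lie in the small Julia set. The first bound is optimal up to a constant, and the other two have optimal exponents. We deduce one conjecture of de Thélin, Dinh and Kaufmann, disprove their other conjecture as stated for $k\ge2$, and prove its cycle-invariant version.

## 1. Introduction

Let $f$ be a holomorphic endomorphism of $\mathbb P^k$, $k\geq 1$, of algebraic degree $d\ge2$. Let $\mu$ be its equilibrium measure and $J_k=\operatorname{supp}\mu$. Let $P_n$ be the set of fixed points of $f^n$, counted with multiplicity, so that $|P_n|=1+d^n+\dots+d^{kn}$. For $Q\subset P_n$, with or without multiplicities, put
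$$\Delta_n(Q,\phi)=\Big|d^{-kn}\sum_{a\in Q}\phi(a)-\int\phi\,d\mu\Big|.$$

### Known results

Lyubich [Ly] for $k=1$, and Briend and Duval [BD1] in general, proved that $\Delta_n(P_n,\phi)\to0$ for continuous $\phi$. The best rates known to us are the following.

* **Any dimension.** For $0<\gamma<1$ let
$$P_{n,\gamma}=\{a\in P_n\cap J_k:\ \|Df^n(a)^{-1}\|\le d^{-(1-\gamma)n/2}\}.$$
De Thélin, Dinh and Kaufmann [DDK, Theorem 1.1] proved that $\Delta_n(Q,\phi)\le C\xi^{\alpha n}\|\phi\|_{C^\alpha}$ for $P_{n,\gamma}\subset Q\subset P_n$ and $0<\alpha\le1$. Here $\xi<1$ depends on $f$ and $\gamma$. For polarized endomorphisms over number fields, Yap [Ya] and Dinh–Yap [DY] obtained exponential rates, also depending on $f$.
* **Dimension one, $\alpha\le1$.** Gauthier and Vigny [GV] proved the rate $(nd^{-n})^{\alpha/2}$, extending work of Favre and Rivera-Letelier [FRL] over number fields.
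* **Dimension one, $\alpha=2$.** Okuyama [Ok] proved the rate $d^{-n+o(n)}$ assuming the exponentwise version of Hypothesis H of [PRS]. That hypothesis was known for unicritical polynomials [Pr] and for topological Collet–Eckmann maps.

The paper [DDK] ends with two conjectures, each stated for all $1<\lambda<d^{1/2}$. Conjecture 6.2 says that $\Delta_n(P_{n,\gamma},\phi)\le C\lambda^{-n}\|\phi\|_{C^1}$ for some $\gamma$. Conjecture 6.3 says that only $O(\lambda^{-n}d^{kn})$ points of $P_n$ are non-repelling or outside $J_k$.

### New results

Write $\Lambda_n=\exp(A\,n^{3/4}\log n)$, where $A=A(f)$ is a sufficiently large constant. For $1<\alpha<2$, the notation $C^\alpha$ means $C^{1,\alpha-1}$.

**Theorem A.** *For every $f$ there are constants $C_\alpha$ and $C$ such that, for all $n\ge2$,*

(a) $\ \Delta_n(P_n,\phi)\le C_\alpha\, d^{-\alpha n/2}\|\phi\|_{C^\alpha}$ *for $0<\alpha<2$;*

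(b) $\ \Delta_n(P_n,\phi)\le C\Lambda_n\, d^{-n}\|\phi\|_{C^2}$.

In particular, the Wasserstein distance $W_1$ between $\mu$ and the normalized counting measure of $P_n$ is $O(d^{-n/2})$. Both parts improve the results above already for $k=1$.

For $K\ge2$, let $R_n(K)$ be the set of $a\in P_n\cap J_k$ whose cycle contains a point $a'$ with $\|Df^n(a')^{-1}\|\le1/K$. Every eigenvalue of $Df^n(a)$ then has modulus at least $K$, so $a$ is simple and repelling.

**Theorem B.** *For all $n\ge2$ and $K\ge2$, counting multiplicities,*
$$|P_n\setminus R_n(K)|\le \Lambda_nK^2d^{(k-1)n}.$$

**Corollary C.**

1. *Conjecture 6.3 of [DDK] holds, and it holds for all $\lambda<d$.*
2. *Theorem A holds for every $Q$ with $R_n(2)\subset Q\subset P_n$, for instance the set of repelling points of $P_n\cap J_k$. For $\alpha\le1$, part (a) also holds for the points of exact period $n$.*
3. *Let $\widehat P_{n,\gamma}$ be the union of the cycles that meet $P_{n,\gamma}$. If $\alpha<2\gamma$, part (a) holds for every $Q$ with $\widehat P_{n,\gamma}\subset Q\subset P_n$.*

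*Proof.* Part 1 is Theorem B with $K=2$. For the other parts use
$$\Delta_n(Q,\phi)\le\Delta_n(P_n,\phi)+d^{-kn}|P_n\setminus Q|\,\|\phi\|_\infty .$$
There are $O(d^{kn/2})$ distinct points of $P_n$ of exact period less than $n$. For large $n$ we have $\widehat P_{n,\gamma}=R_n(d^{(1-\gamma)n/2})$, so $|P_n\setminus\widehat P_{n,\gamma}|\le\Lambda_nd^{(k-\gamma)n}$. ∎

Thus Conjecture 6.2 holds for $\widehat P_{n,\gamma}$, for every $\gamma>1/2$, and even at the endpoint $\lambda=d^{1/2}$. When $k=1$ we have $\widehat P_{n,\gamma}=P_{n,\gamma}$. In higher dimension the passage to whole cycles is necessary, by part 3 of the next theorem.

**Theorem D.**

1. *For all $k,d$ there are a map $f$ and non-zero smooth functions $\phi_n$ with $\Delta_n(P_n,\phi_n)\ge c_\alpha d^{-\alpha n/2}\|\phi_n\|_{C^\alpha}$ for $0<\alpha\le2$, where $c_\alpha>0$.*
2. *For all $k,d$ there is a map $f$ with at least $d^{(k-1)n}$ non-repelling points in $P_n\setminus J_k$.*
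3. *For all $k\ge2$, $d\ge3$ and $0<\varepsilon<1$ there is a map $f$ with $\Delta_n(P_{n,\gamma},1)\ge d^{-\varepsilon n-3}$ for all $\gamma$ and all large $n$. Hence Conjecture 6.2 of [DDK] is false as stated.*

We do not claim that the subexponential factor $\Lambda_n$ is optimal.

### Method

We perturb the equation $f^n(x)=x$ to $f^n(x)=\tau(x)$, where $\tau$ is an automorphism at distance about $2^{-n^2}$ from the identity. On average over $\tau$, the solutions equidistribute at the rate $n^2d^{-n}$ (§3). All but $d^{(k-1)n+o(n)}$ solutions then close up to repelling periodic points (§4). This gives Theorems B and A(b). A summation over the scales of $\tau$ gives the exact order in A(a) (§5).

Several ideas are borrowed. Counting inverse branches goes back to [Ly, BD2]. Lemma 2.2 is Ueda's normality argument [Ue], and Lemma 2.4 is Gromov's volume argument [Gr]. The use of Taylor approximation with Bézout's theorem follows Yomdin [Yo]. In dimension one, [PRS] separates cycles according to whether they admit a univalent pull-back at some point. Lemma 5.1 is a variant of [DDK, Proposition 3.1]. We use no result of [DDK].

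## 2. Preliminaries

Constants $C,c>0$ depend only on $f$, and on $\alpha$ where it occurs. We assume that $n$ is large, since bounded $n$ are handled by enlarging the constants.

Let $\omega$ be the Fubini–Study form with $\int\omega^k=1$. Normalize the distance by $\sin\operatorname{dist}([z],[z'])=\|z\wedge z'\|/(\|z\|\|z'\|)$. Then
$$\operatorname{dist}([z],[z'])\le2\|z-z'\|/\|z\|.\tag{2.1}$$
A *chart at $x$* is a map $w\mapsto U[1:w]$ with $U$ unitary and $U[1:0]=x$. In this chart $B(x,s)=\{|w|<\tan s\}$. On $\{|w|<1\}$, Euclidean and Fubini–Study lengths agree up to a factor $2$. Balls of radius at most $1/2$ are geodesically convex.

Fix a Lipschitz constant $L\ge d$ for $f$, and put
$$\operatorname{dist}_m(x,y)=\max_{0\le j\le m}\operatorname{dist}(f^jx,f^jy).$$
Recall from [DS] that $\mu=T^k$, where $T=\omega+dd^cG$ with $G$ continuous and $f^*T=d\cdot T$. Also $f^*\mu=d^k\mu$ and $f^{-1}(J_k)=J_k$.

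We use three standard facts. The first two follow by mollification.

* **Cut-offs.** For any set $E$ and $0<s\le1$ there is a smooth $0\le\chi\le1$, equal to $1$ on $E$ and supported in its $s$-neighbourhood, with $\|\chi\|_{C^\alpha}\le Cs^{-\alpha}$ for $0<\alpha\le2$.
* **Interpolation.** A linear form bounded by $M_0\|\phi\|_\infty$ and by $M_2\|\phi\|_{C^2}$ is bounded by $CM_0^{1-\alpha/2}M_2^{\alpha/2}\|\phi\|_{C^\alpha}$.
* **Lelong's inequalities** [De, Chapter III]. An analytic set of pure dimension $p$ through the centre of a ball of radius $s$ in $\mathbb C^m$ has volume at least $\pi^ps^{2p}/p!$ in that ball. For a positive closed $(1,1)$-current, the mass on the ball of radius $s$, divided by $s^{2m-2}$, is nondecreasing in $s$.

**Lemma 2.1.** *Let $\psi$ be smooth, with $dd^c\psi=S^+-S^-$ for smooth positive closed forms $S^\pm$ of mass at most $1$. Then*
$$\Big|\int\psi\,(f^m)^*\omega^k-d^{km}\int\psi\,d\mu\Big|\le Cd^{(k-1)m}.$$
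*In particular, the bound $Cd^{(k-1)m}\|\psi\|_{C^2}$ holds for every $\psi\in C^2$.*

*Proof.* We have
$$d^{km}\mu-(f^m)^*\omega^k=dd^c(G\circ f^m)\wedge\sum_{i=0}^{k-1}(d^mT)^i\wedge(f^m)^*\omega^{k-1-i}.$$
Integrate by parts. The function $G$ is bounded, and the wedge product of the sum with $S^\pm$ has mass at most $kd^{(k-1)m}$. ∎

An *inverse branch of order $m$* on a ball $B$ of radius at most $1/2$ is a holomorphic map $g:B\to\mathbb P^k$ with $f^m\circ g=\mathrm{id}$. Its image is a connected component of $f^{-m}(B)$, so distinct branches of the same order have disjoint images. For $j\le m$, the map $f^j\circ g$ is a branch of order $m-j$.

Let $V_1$ be the hypersurface of critical values of $f$. If $g(B)\cap V_1=\emptyset$, then $g$ lifts to $d^k$ branches of order $m+1$, one through each preimage of a given point of $g(B)$.

**Lemma 2.2.** *There is $C_0\ge1$ such that every inverse branch $g$ on $B(x,s)$, of any order, satisfies $\operatorname{dist}(g(y),g(x))\le C_0\operatorname{dist}(y,x)/s$.*

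*Proof.* Let $F$ be a homogeneous lift of $f$. Then $\big|d^{-m}\log\|F^m(z)\|-\log\|z\|\big|\le C$ for all $m$ and all $z\ne0$. In a chart at $x$, consider the section $\sigma(w)=U(1,w)$, which satisfies $1\le\|\sigma\|\le2$.

Lift $g$ to a holomorphic map $\tilde g$ into $\mathbb C^{k+1}\setminus\{0\}$. Then $F^m\circ\tilde g$ equals $\sigma$ times a nowhere vanishing function. After dividing $\tilde g$ by a $d^m$-th root of that function, we have $F^m\circ\tilde g=\sigma$. Hence $C^{-1}\le\|\tilde g\|\le C$. The Schwarz lemma and (2.1) give the result. ∎

Put $c_0=1/(4C_0)$.

**Lemma 2.3.** *Summing over all inverse branches $g$ of order $m$ on $B(x,s)$,*
$$\sum_g\ \sup_{B(x,c_0s)}\|Dg\|^2\le Cs^{-2k}d^{(k-1)m}.$$

*Proof.* By Lemma 2.2, $g$ maps $B(x,2c_0s)$ into $B(g(x),1/2)$. The submean inequality in charts gives
$$\sup_{B(x,c_0s)}\|Dg\|^2\le Cs^{-2k}\int_{B(x,s)}g^*\omega\wedge\omega^{k-1}=Cs^{-2k}\int_{g(B(x,s))}\omega\wedge(f^m)^*\omega^{k-1}.$$
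The images are disjoint, and the last form has total mass $d^{(k-1)m}$. ∎

**Lemma 2.4.** *Let $V$ be a hypersurface, $m\ge0$ and $0<\theta\le1/2$. There is a set $Y_m\subset V$, $\theta$-dense in $V$ for $\operatorname{dist}_m$, with $|Y_m|\le C\theta^{-2k}d^{(k-1)m}\deg V$.*

*Proof.* Take a maximal $\theta$-separated subset $Y_m$. Let $\Gamma=\{(y,fy,\dots,f^my):y\in V\}$, and let $\omega'$ be the product Kähler form on $(\mathbb P^k)^{m+1}$. Then
$$\int_\Gamma\omega'^{\,k-1}=(1+d+\dots+d^m)^{k-1}\deg V.$$
For $y\in Y_m$, take the Euclidean ball of radius $\theta/2$ in the product of the charts at the points $f^jy$. These balls are disjoint. By Lelong's inequality each contributes at least $c\theta^{2k-2}$ to the integral, with $c$ independent of $m$. ∎

## 3. Perturbing the equation

Let $q=(k+1)^2$, and view $t\in\mathbb C^q$ as a square matrix. Write $\mathbb B_s=\{|t|<s\}$ and $\Omega=dd^c|t|^2$. For $t\in\mathbb B_1$, let $\tau_t$ be the automorphism of $\mathbb P^k$ induced by $I+t$. By (2.1), $\tau_t^{\pm1}$ moves points by at most $2|t|$. For small $|t|$, both maps are $2$-Lipschitz. Set
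$$h_t=\tau_t^{-1}\circ f^n,\qquad \Sigma=\{(t,x)\in\mathbb B_1\times\mathbb P^k:h_t(x)=x\},\qquad r=2^{-n^2}.$$
Let $\pi:\Sigma\to\mathbb B_1$ and $\mathrm{pr}:\Sigma\to\mathbb P^k$ be the projections.

The map $\Psi(t,x)=(x,\tau_tx)$ is a submersion to $\mathbb P^k\times\mathbb P^k$, and $\mathrm{pr}$ is its pull-back by $\iota=(\mathrm{id},f^n)$. So $\Sigma$ is a manifold of dimension $q$. Integration along fibres commutes with this base change. Thus, for a smooth compactly supported form $\Theta$ on $\mathbb B_1$,
$$\mathrm{pr}_*\pi^*\Theta=\iota^*\Psi_*\Theta.\tag{3.1}$$
The form $\Psi_*\Theta$ is smooth and independent of $n$.

Let $\omega_1,\omega_2$ be the Fubini–Study forms of the two factors. If $\Xi$ is a fixed smooth real $(k-1,k-1)$-form on $\mathbb P^k\times\mathbb P^k$, then $C(\omega_1+\omega_2)^{k-1}\pm\Xi$ are strongly positive for some $C$. Pulling back by $\iota$ gives
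$$\operatorname{mass}(\iota^*\Xi)\le C_\Xi\,d^{(k-1)n}.\tag{3.2}$$

The tangent space of $\Sigma$ at $(t,x)$ is given by
$$(Dh_t(x)-I)\dot x=A_{t,x}\dot t,\qquad A_{t,x}=D\tau_t(x)^{-1}\partial_t\tau_t(x).$$
For $|t|\le1/2$, the map $A_{t,x}$ has a uniformly bounded right inverse. Hence $\pi$ is locally invertible exactly where $Dh_t(x)-I$ is invertible. At such points with $|t|\le1/2$,
$$\|(Dh_t(x)-I)^{-1}\|\le C\|\partial x/\partial t\|.\tag{3.3}$$
Each $h_t$ has $|P_n|$ fixed points counted with multiplicity. So $\pi$ is a branched covering of degree $|P_n|$.

**Lemma 3.1.** *For $0<s\le1/2$,*
$$\int_{\mathbb B_s}\sum_{x\in\operatorname{Fix}h_t}\Big\|\frac{\partial x}{\partial t}\Big\|^2\,\Omega^q\ \asymp\ \int_{\pi^{-1}(\mathbb B_s)}\mathrm{pr}^*\omega\wedge\pi^*\Omega^{q-1}\ \le\ Cs^{2q-2}d^{(k-1)n}.$$
*Consequently there is $t\in\mathbb B_r$ such that every fixed point $x$ of $h_t$ is simple and satisfies*
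$$\|(Dh_t(x)-I)^{-1}\|\le r^{-2}.\tag{3.4}$$

*Proof.* The comparison of the two integrals is a change of variables. For $s=1/2$, apply (3.1) and (3.2) to $\Theta=\chi\Omega^{q-1}$, where $\chi$ is a cut-off equal to $1$ on $\mathbb B_{1/2}$. For smaller $s$, use Lelong's monotonicity for the positive closed current $\pi_*\mathrm{pr}^*\omega$.

Taking $s=r$, we find a regular value $t\in\mathbb B_r$ of $\pi$ with $\sum_x\|\partial x/\partial t\|^2\le Cr^{-2}d^{(k-1)n}$. Now (3.3) gives (3.4). ∎

Fix a smooth radial probability measure $\Theta_1$ with compact support in $\mathbb B_1$. Let $\Theta_s$ be its image under $t\mapsto st$. Define $\nu_s=\mathrm{pr}_*\pi^*\Theta_s$, that is,
$$\langle\nu_s,\phi\rangle=\int\sum_{x\in\operatorname{Fix}h_t}\phi(x)\ \Theta_s(t).$$

**Lemma 3.2.** $\ |\langle\nu_{1/2}-d^{kn}\mu,\phi\rangle|\le Cd^{(k-1)n}\|\phi\|_{C^2}$.

*Proof.* The smooth closed form $\Psi_*\Theta_{1/2}$ is an average of the graphs of the maps $\tau_t$. It is therefore cohomologous to the diagonal. By the $dd^c$-lemma it equals $\sum_{j=0}^k\omega_1^{k-j}\wedge\omega_2^j+dd^c\Xi$, with $\Xi$ smooth, real and independent of $n$. By (3.1),
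$$\nu_{1/2}=\sum_{j=0}^k\omega^{k-j}\wedge(f^n)^*\omega^j+dd^c\iota^*\Xi.$$
The terms with $j<k$ have mass at most $d^{(k-1)n}$. Apply Lemma 2.1 to the term $j=k$, and (3.2) to the last term. ∎

Let $s\le1/2$, and let $W$ be a union of connected components of $\pi^{-1}(\mathbb B_s)$. Write $\deg W$ for its degree over $\mathbb B_s$, and put
$$\mathcal A(W)=s^{2-2q}\int_W\mathrm{pr}^*\omega\wedge\pi^*\Omega^{q-1}.$$

**Lemma 3.3.** *For $0<\alpha\le2$,*
$$\Big|\int_W(\phi\circ\mathrm{pr})\,\pi^*(\Theta_s-\Theta_{s/2})\Big|\le C(\deg W)^{1-\alpha/2}\mathcal A(W)^{\alpha/2}\|\phi\|_{C^\alpha}.$$

*Proof.* The left side is at most $2\deg W\,\|\phi\|_\infty$.

The measure $\Theta_1-\Theta_{1/2}$ is smooth, radial and of total mass zero. So its Newtonian potential is smooth and has compact support in $\mathbb B_1$. By scaling, $\Theta_s-\Theta_{s/2}=dd^c(\psi_s\Omega^{q-1})$, where $\psi_s$ has compact support in $\mathbb B_s$ and $|\psi_s|\le Cs^{2-2q}$. Stokes' theorem on $W$ bounds the left side by $C\mathcal A(W)\|\phi\|_{C^2}$. Now interpolate. ∎

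Take $W=\pi^{-1}(\mathbb B_s)$ and $\alpha=2$, and sum over $s=2^{-j}$ for $1\le j<n^2$. Lemmas 3.1–3.3 give
$$|\langle\nu_r-d^{kn}\mu,\phi\rangle|\le Cn^2d^{(k-1)n}\|\phi\|_{C^2}.\tag{3.5}$$

**Lemma 3.4.** *The balls $B(a,\sqrt r)$, $a\in R_n(2)$, are disjoint. For every $t\in\mathbb B_r$, each of them contains exactly one fixed point of $h_t$, counted with multiplicity.*

*Proof.* The matrix $M=Df^n(a)-I$ satisfies $|\det M|\ge1$ and $\|M\|\le2L^n$. So $\|M^{-1}\|\le e^{Cn}$. In a chart at $a$, the map $f^n$ is holomorphic and bounded on a ball of radius $cL^{-n}$. Cauchy's estimates give
$$|h_t(w)-w-Mw|\le e^{Cn}|w|^2+Cr<|Mw|\qquad\text{for }\sqrt r\le|w|\le3\sqrt r.$$
By Rouché's theorem, $h_t$ has exactly one fixed point in $B(a,\sqrt r)$, and exactly one in $B(a,2\sqrt r)$. The latter statement, for $t=0$, gives disjointness. ∎

## 4. Proofs of Theorems B and A(b)

Put
$$N=\lceil n^{1/4}\rceil,\qquad\theta=L^{-2N},\qquad\rho=L^{-3N^3},\qquad\epsilon=6L^{2n}r.$$
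We write $x_j=f^j(x)$. If $|t|<r$ and $h_t(x)=x$, then $\operatorname{dist}(x_{j+n},x_j)\le2L^jr$. Hence
$$\operatorname{dist}(x_i,x_j)\le\epsilon\quad\text{whenever }0\le i,j\le3n\text{ and }i\equiv j \pmod n.\tag{4.1}$$

### Few nondegenerate fixed points have nearby orbits

**Lemma 4.1.** *Let $|t|<r$, and let $X$ be a set of fixed points of $h=h_t$ satisfying (3.4). Suppose that for some $0\le j_0\le2n$ the set $f^{j_0}(X)$ has $\operatorname{dist}_n$-diameter at most $4C_0\theta$. Then $|X|\le n^{3kN^3}$.*

*Proof.* By (4.1), $X$ itself has $\operatorname{dist}_n$-diameter at most $5C_0\theta$. Fix $z\in X$. Choose $0=n_0<\dots<n_\ell=n$ with gaps at most $N$ and $\ell\le N^3$.

Write $h=H_{\ell-1}\circ\dots\circ H_0$, where $H_i=f^{n_{i+1}-n_i}$, except that the last factor is also composed with $\tau_t^{-1}$. Use charts at the points $f^{n_i}(z)$ for $i<\ell$. Use the initial chart at $z$ again for the final target. With $R=L^{-N}/4$, each $H_i$ becomes a $4L^N$-Lipschitz holomorphic map from $\{|w|<R\}$ to the unit ball, fixing $0$.

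Let $\widetilde H_i$ be its Taylor polynomial of degree $n^3$. By Cauchy's estimates, $|H_i-\widetilde H_i|\le2^{-n^3}$ on $\{|w|\le R/2\}$. The composition $\tilde h=\widetilde H_{\ell-1}\circ\dots\circ\widetilde H_0$ is a polynomial map of degree at most $n^{3N^3}$.

Let $x\in X$ and $|w-x|\le3r^3$. The successive images of $w$ under the $H_i$ have modulus at most $R/4$, because $\theta/R\to0$. Let $e_i$ be the distance between the $i$-th images of $w$ under the two sequences of maps. Then $e_0=0$, and $e_{i+1}\le4L^Ne_i+2^{-n^3}$ as long as $e_i\le R/4$. By induction, $e_i\le e^{Cn}2^{-n^3}<r^6$ for all $i\le\ell$. Thus $|\tilde h(w)-h(w)|<r^6$.

Put $M=Dh(x)-I$. On the same ball, Cauchy's estimates and (3.4) give
$$|h(w)-w-M(w-x)|\le e^{Cn}|w-x|^2,\qquad|M(w-x)|\ge\tfrac12r^2|w-x|.$$
So $x$ is the only fixed point of $h$ in this ball. Hence the balls $\{|w-x|\le r^3\}$, $x\in X$, are disjoint. On the boundary of each of them,
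$$|\tilde h(w)-w-M(w-x)|\le(e^{Cn}+1)r^6<|M(w-x)|.$$
By Rouché's theorem each contains exactly one zero of $\tilde h-\mathrm{id}$. By Bézout's theorem this map has at most $n^{3kN^3}$ isolated zeros. ∎

### Orbits without inverse branches follow the postcritical set

Let $V=V_1\cup f(V_1)\cup\dots\cup f^{N^2-1}(V_1)$. It is a hypersurface of degree at most $e^{CN^2}$. Call an integer $b\ge n$ *free for $x$* if some inverse branch of order $n$ on $B(x_b,\rho)$ sends $x_b$ to $x_{b-n}$.

**Lemma 4.2.** *If $b\geq n$ is not free for $x$, there are $b'\in(b-n,b]$ and $y\in V$ such that*
$$\operatorname{dist}(f^{j-b'}y,\,x_j)\le C_0\theta\qquad\text{for }b'\le j\le b+N^3.$$

*Proof.* Put $\rho_i=L^{-N^3}\theta^i$ for $0\le i\le N^2$, so that $\rho_{N^2}=\rho$. Let $m_i$ be the largest $m\le n$ for which a branch of order $m$ on $B(x_b,\rho_i)$ sends $x_b$ to $x_{b-m}$. Then
$$0\le m_0\le\dots\le m_{N^2}<n\le N^4.$$
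So $m_{i+1}-m_i<N^2$ for some $i$.

Let $g$ and $g'$ be the corresponding branches, of orders $m_i$ and $m_{i+1}$. Since $m_{i+1}<n$ is maximal, $g'(w)\in V_1$ for some $w\in B(x_b,\rho_{i+1})$. Therefore
$$y:=g(w)=f^{m_{i+1}-m_i}(g'(w))\in V.$$
Put $b'=b-m_i$. For $b'\le j\le b$, the required inequality is Lemma 2.2 applied to the branch $f^{j-b'}\circ g$ on $B(x_b,\rho_i)$. For $b\le j\le b+N^3$, the distance is at most $L^{N^3}\rho_{i+1}\le\theta$. ∎

### Proof of Theorem B

Fix $t\in\mathbb B_r$ as in Lemma 3.1. Then $h_t$ has $|P_n|$ distinct fixed points, all satisfying (3.4). We discard three classes of them. In each class we give the points labels, in such a way that Lemma 4.1 applies to the set of points with a given label.

**Class 1: no $b\in[n,3n]$ is free for $x$.** Put $t_0=3n$. As long as $t_i>2n$, apply Lemma 4.2 with $b=t_i-N^3$, and set $t_{i+1}=b'$. Then $0<t_{i+1}\le t_i-N^3$. On the time interval $[t_{i+1},t_i]$, the orbit of $x$ stays within $C_0\theta$ of an orbit starting in $V$.

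After at most $N$ steps we reach a time $j_0\le2n$. Cut $[j_0,j_0+n]$ at the times $t_i$. This gives at most $N$ intervals of total length $n$, each an initial part of some $[t_{i+1},t_i]$.

Let $Y_m$ be the sets given by Lemma 2.4 for $V$ and $\theta$. For each of our intervals $[j,j+m]$ there is $y\in Y_m$ with $\operatorname{dist}_m(x_j,y)\le(C_0+1)\theta\le2C_0\theta$. Label $x$ by the intervals and by these points $y$. For two points $x,x'$ with the same label, $\operatorname{dist}_n(x_{j_0},x'_{j_0})\le4C_0\theta$. The number of labels is at most
$$N(3n+1)^{N+1}\big(C\theta^{-2k}\deg V\big)^Nd^{(k-1)n}\le e^{CN^3}d^{(k-1)n}.$$

**Labels for the other points.** Put $\rho'=\theta\rho$. Fix a set $\mathcal N$ of at most $C\rho'^{-2k}$ points such that the balls $B(\zeta,\rho')$, $\zeta\in\mathcal N$, cover $\mathbb P^k$.

For $x$ not in Class 1, choose a free time $b\in[n,3n]$ and a point $\zeta\in\mathcal N$ with $x_b\in B(\zeta,\rho')$. Let $g$ be the restriction to $B(\zeta,\rho/2)$ of the branch sending $x_b$ to $x_{b-n}$. Label $x$ by $(b,\zeta,g)$. By Lemma 2.2, applied to the branches $f^j\circ g$, the points with a given label satisfy the hypothesis of Lemma 4.1 with $j_0=b-n$. There are at most $e^{CN^3}$ pairs $(b,\zeta)$.

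**Class 2: $\sup_{B(\zeta,c_0\rho/2)}\|Dg\|>1/K$.** By Lemma 2.3 there are at most $CK^2\rho^{-2k}d^{(k-1)n}$ such branches for each $\zeta$. This gives at most $e^{CN^3}K^2d^{(k-1)n}$ labels.

For all remaining points, $g$ is $\frac12$-Lipschitz on $B(\zeta,c_0\rho/2)$, and this ball contains $\overline B(x_b,5\rho')$. By (4.1), $\operatorname{dist}(g(x_b),x_b)\le\epsilon<\rho'$. It follows that
$$g(B(\zeta,\rho'))\subset B(\zeta,3\rho'),\qquad g(\overline B(x_b,5\rho'))\subset\overline B(x_b,5\rho').\tag{4.2}$$

**Class 3: $x$ is in neither class above, and $B(\zeta,4\rho')\cap J_k=\emptyset$.** Let $\chi$ be a cut-off equal to $1$ on $B(\zeta,3\rho')$ and supported in $B(\zeta,4\rho')$. Since $\int\chi\,d\mu=0$, Lemma 2.1 gives
$$\int\chi\,(f^n)^*\omega^k\le C\rho'^{-2}d^{(k-1)n}.$$
For fixed $\zeta$, the sets $g(B(\zeta,\rho'))$ are disjoint. By (4.2), each contributes at least $c\rho'^{2k}$ to this integral. So there are at most $e^{CN^3}d^{(k-1)n}$ labels.

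By Lemma 4.1, the three classes together contain at most
$$n^{3kN^3}e^{CN^3}K^2d^{(k-1)n}\le\Lambda_nK^2d^{(k-1)n}$$
points.

**The points that remain.** Let $x$ belong to none of the classes. By (4.2), $g$ is a contraction of $\overline B(x_b,5\rho')$. Its fixed point $a'$ is within $2\epsilon$ of $x_b$. This ball meets $J_k$, which is closed and backward invariant, so $a'\in J_k$. Moreover $f^n(a')=a'$ and $\|Df^n(a')^{-1}\|=\|Dg(a')\|\le1/K$.

Hence $a=f^{3n-b}(a')$ belongs to $R_n(K)$. By (4.1),
$$\operatorname{dist}(a,x)\le2L^{2n}\epsilon+\epsilon<\sqrt r.$$
By Lemma 3.4 the map $x\mapsto a$ is injective. Therefore $|R_n(K)|\ge|P_n|-\Lambda_nK^2d^{(k-1)n}$. Since the points of $R_n(K)$ are simple, Theorem B follows. ∎

### Proof of Theorem A(b)

For any $t\in\mathbb B_r$, Lemma 3.4 matches the points of $R_n(2)$ with distinct simple fixed points of $h_t$ at distance less than $\sqrt r$. By Theorem B, at most $4\Lambda_nd^{(k-1)n}$ points remain unmatched on each side. Averaging over $t$, we get for $0<\alpha\le2$
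$$\Big|\langle\nu_r,\phi\rangle-\sum_{a\in P_n}\phi(a)\Big|\le C\Lambda_nd^{(k-1)n}\|\phi\|_{C^\alpha}.\tag{4.3}$$
Together with (3.5), this proves Theorem A(b). ∎

We also obtain the exponentwise Hypothesis H, as formulated in [Ok], for every rational map.

**Corollary 4.3.** *Let $k=1$ and $\eta>1$. For large $n$, every subset of $P_n$ of $\operatorname{dist}_n$-diameter less than $\eta^{-n}$ has at most $\eta^n$ points.*

*Proof.* At most $4\Lambda_n$ of its points lie outside $R_n(2)$. Lemma 4.1 with $t=0$ bounds the number of the others by $n^{3N^3}$. ∎

## 5. Proof of Theorem A(a)

Interpolating A(b) would leave a factor $\Lambda_n^{\alpha/2}$. To remove it, we show that most sheets of $\Sigma$ over $\mathbb B_s$ extend to graphs over the much larger ball $\mathbb B_{\sqrt s}$.

For a positive closed $(1,1)$-current $S$ on $\mathbb P^k$, put $\sigma_S=S\wedge\omega^{k-1}$, and let $\|S\|$ be its total mass. Let $\beta=\log d/(2k\log L)$, so that $0<\beta\le1/2$.

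**Lemma 5.1.** *For $0<v\le1$,*
$$\int\sigma_S(B(x,v))\,d\mu(x)\le Cv^{2k-2+\beta}\|S\|.$$

*Proof.* We may assume that $v$ is small and $\|S\|=1$. By regularization and Fatou's lemma, we may also assume that $S=\omega+dd^cu$ with $u$ smooth.

Let $\tilde u$ be the Haar average of $u\circ U$ over the unitary matrices with $\|U-I\|\le10v$, in operator norm. This set of matrices is invariant under conjugation. So the distribution of $Ux$ is invariant under the stabilizer of $x$. It is therefore a mixture of the uniform measures on the spheres $\partial B(x,s)$, with $s\le20v$.

The radii $s\ge2v$ have total weight at least $c$. Indeed, our set of matrices contains the ball of radius $v$ around a rotation that moves $x$ by $5v$.

By Green's formula, the mean of $u-u(x)$ over $\partial B(x,s)$ is a positive constant times
$$\int_0^s\frac{(\sigma_S-\omega^k)(B(x,s'))}{\operatorname{area}\partial B(x,s')}\,ds'.$$
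Hence, for a suitable constant $C_1$,
$$\psi(x):=\tilde u(x)-u(x)+C_1v^2\ \ge\ c\,v^{2-2k}\sigma_S(B(x,v))\ \ge\ 0.$$
We have $\int\psi\,\omega^k=C_1v^2$, and $dd^c\psi$ is a difference of smooth positive closed forms of mass $1$. Since $(f^m)^*\omega^k\le L^{2km}\omega^k$, Lemma 2.1 gives
$$\int\psi\,d\mu\le C_1L^{2km}v^2+Cd^{-m}.$$
Take the largest $m$ with $L^{2km}\le1/v$. The right side is then at most $Cv^\beta$. ∎

For $0<u\le1/2$, let $Z(m,u)$ be the set of points $y$ for which there is **no** branch $g$ of order $m$ on $B(f^my,u)$ with $g(f^my)=y$ and $\sup\|Dg\|\le d^{-m/4}$. Its complement is closed, by the Arzelà–Ascoli theorem.

**Lemma 5.2.** $\ \mu(Z(m,u))\le C(u^\beta+u^{-2k}d^{-m/2})$.

*Proof.* We may assume that $v=u/c_0\le1/4$. Put $v_j=v\big(1+\frac1{j+1}\big)$ and $S_j=(f^j)_*[V_1]$. Then $\|S_j\|=d^{(k-1)j}\deg V_1$.

Fix $x$. Let $b_j$ be the number of branches $g$ of order $j$ on $B(x,v_j)$. Let $e_j$ be the number of those for which $g(B(x,v_{j+1}))$ meets $V_1$. Then $b_0=1$ and $b_{j+1}\ge d^k(b_j-e_j)$.

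For a branch counted by $e_j$, Lelong's inequality shows that the hypersurface $g^{-1}(V_1)$ has volume at least $c(v_j-v_{j+1})^{2k-2}$. Since the branches have disjoint images, these volumes add up to at most $C\sigma_{S_j}(B(x,2v))$. Thus
$$1-d^{-km}b_m\le\sum_{j<m}d^{-kj}e_j\le C\sum_{j\ge0}d^{-kj}(j+2)^{4k}v^{2-2k}\sigma_{S_j}(B(x,2v)).$$
By Lemma 5.1, the $\mu$-integral of the right side is at most $Cv^\beta\sum_j(j+2)^{4k}d^{-j}\le Cu^\beta$.

By Lemma 2.3, at most $Cu^{-2k}d^{km-m/2}$ of the $b_m$ branches have $\sup_{B(x,u)}\|Dg\|>d^{-m/4}$. The others give distinct points of $f^{-m}(x)\setminus Z(m,u)$. We conclude using the identity $\mu(Z)=d^{-km}\int|f^{-m}(x)\cap Z|\,d\mu(x)$, in which preimages are counted with multiplicity. ∎

Let $G_n(u)$ be the set of $a\in P_n$ for which there is a branch $g$ of order $n$ on $B(a,u)$ with $g(a)=a$ and $\sup\|Dg\|\le1/4$. Such points are simple.

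**Proposition 5.3.** *For $0<u\le1/4$,*
$$|P_n\setminus G_n(u)|\le C(u^\beta+e^{-cn})\,d^{kn}.$$

*Proof.* Let $m$ be the largest integer with $L^m\le d^{n/8}$, so that $cn\le m\le n/8$. Put $u_*=d^{-m/(8k)}$. Since $G_n(u)$ grows as $u$ decreases, we may assume that $u\ge u_*$.

We first note that the $uL^{-m}$-neighbourhood of $Z(m,u)$ lies in $Z(m,2u)$. Indeed, let $y\notin Z(m,2u)$, with corresponding branch $g$. The ball $B(y,uL^{-m})$ is connected, and $f^m$ maps it into $B(f^my,u)$. So it lies in the image of $g$, and none of its points belongs to $Z(m,u)$.

Apply Theorem A(b) to a cut-off between these two sets. Using Lemma 5.2 and $\Lambda_n\le d^{n/2}$, we get
$$d^{-kn}|P_n\cap Z(m,u)|\le C\big(u^\beta+u^{-2k}d^{-m/2}+L^{2m}u^{-2}d^{-n/2}\big)\le Cu^\beta.\tag{5.1}$$
The last step holds because the second and third terms are at most $d^{-m/4}=u_*^{2k}$.

The map $f$ permutes $R_n(2)$. For $a\in R_n(2)$, let $(a_j)_{j\in\mathbb Z}$ be its periodic orbit. Discard $a$ if $a_{-m}\in Z(m,u)$, or if some $a_j$ lies in $Z(m,u_*)$. By (5.1) this discards at most $C(u^\beta+nu_*^\beta)d^{kn}$ points.

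For a remaining point $a$, a branch of order $m$ maps $B(a,u)$ into $B(a_{-m},u_*)$, since $d^{-m/4}\le u_*$. Further branches map $B(a_{-jm},u_*)$ into $B(a_{-(j+1)m},u_*)$. All of them have derivative at most $d^{-m/4}$.

Composing them gives a branch of some order $n'\in[n,n+m)$ on $B(a,u)$. It sends $a$ to $a_{-n'}$ and has derivative at most $d^{-n/4}$. Its composition with $f^{n'-n}$ is a branch of order $n$ fixing $a$, with derivative at most $L^md^{-n/4}\le1/4$. So $a\in G_n(u)$. Finally, Theorem B bounds $|P_n\setminus R_n(2)|$. ∎

*Proof of Theorem A(a).* We claim that for $0<s\le1/2$,
$$|\langle\nu_s-\nu_{s/2},\phi\rangle|\le C\Big[s^{\alpha/2}+(s^{\beta/2}+e^{-cn})^{1-\alpha/2}\Big]d^{kn-\alpha n/2}\|\phi\|_{C^\alpha}.\tag{5.2}$$
For $s$ larger than a fixed positive constant, this follows directly from Lemmas 3.1 and 3.3. So let $s$ be small, and put $u=4\sqrt s$.

Let $a\in G_n(u)$, with branch $g$, and let $|t|<\sqrt s$. The map $g\circ\tau_t$ is $\frac12$-Lipschitz on $\overline B(a,u/2)$ and sends this ball into $B(a,u/4)$. Its fixed point $x_a(t)$ depends holomorphically on $t$. It satisfies $x_a(0)=a$ and $(t,x_a(t))\in\Sigma$.

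Since $\Sigma$ is a manifold of dimension $q$, the graph of $x_a$ is a connected component of $\pi^{-1}(\mathbb B_{\sqrt s})$. Distinct points $a$ give distinct components. Let $W_1$ be the union of these graphs restricted to $\mathbb B_s$, and let $W_2=\pi^{-1}(\mathbb B_s)\setminus W_1$.

Apply the submean inequality to $Dx_a$ in a chart at $a$, and then Lemma 3.1 with radius $\sqrt s$. This gives
$$\mathcal A(W_1)\le Cs^2\sum_a\sup_{\mathbb B_s}\|Dx_a\|^2\le Cs^{2-q}\sum_a\int_{\mathbb B_{\sqrt s}}\|Dx_a\|^2\,\Omega^q\le Cs\,d^{(k-1)n}.$$
Also $\deg W_1\le2d^{kn}$. For $W_2$, Lemma 3.1 and Proposition 5.3 give
$$\mathcal A(W_2)\le Cd^{(k-1)n},\qquad\deg W_2\le C(s^{\beta/2}+e^{-cn})d^{kn}.$$
Lemma 3.3, applied to $W_1$ and to $W_2$, proves (5.2).

Now sum (5.2) over $s=2^{-j}$ for $1\le j<n^2$. Because $0<\alpha<2$, the sum of the brackets is bounded independently of $n$. Adding the interpolated form of Lemma 3.2, we obtain
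$$|\langle\nu_r-d^{kn}\mu,\phi\rangle|\le Cd^{kn-\alpha n/2}\|\phi\|_{C^\alpha}.$$
The theorem follows from this, from (4.3), and from $\Lambda_nd^{-n}\le C_\alpha d^{-\alpha n/2}$. ∎

## 6. Proof of Theorem D

**Part 1.** Multiplication by $\sqrt{-d}$ on $\mathbb C/\mathbb Z[\sqrt{-d}]$ induces a Lattès map of degree $d$ on $\mathbb P^1$. Its $k$-th symmetric product is an endomorphism of $\mathbb P^k$ of degree $d$. The equilibrium measure is the image of a Haar measure under a finite holomorphic map, so it is absolutely continuous.

The $\kappa d^{-n/2}$-neighbourhood of $P_n$ has volume at most $C\kappa^{2k}$. For a small fixed $\kappa$, its $\mu$-measure is therefore at most $1/2$. Let $\phi_n$ be a cut-off equal to $1$ on $P_n$ and supported in this neighbourhood. Then $\Delta_n(P_n,\phi_n)\ge1/2$ and $\|\phi_n\|_{C^\alpha}\le Cd^{\alpha n/2}$.

**Part 2.** Take $f=[z_0^d:\dots:z_k^d]$. The hyperplane $\{z_0=0\}$ is critical, misses the torus $J_k$, and contains at least $d^{(k-1)n}$ points of $P_n$. This example also shows that the factor $d^{-n}$ in A(b) cannot be improved, even for one fixed smooth function.

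**Part 3.** Put $\kappa=1-\frac1{d-1}\in[\frac12,1)$ and $M=d\,2^{d-1}$. For large $\lambda>0$, let
$$p(z)=\lambda z(z-1)^{d-1},\qquad f(z,w,y_3,\dots,y_k)=\big(p(z),\,w^d+z,\,y_3^d,\dots,y_k^d\big).$$
This polynomial map extends to an endomorphism of $\mathbb P^k$ of degree $d$. We require that $\lambda_1:=\lambda^{1/(d-1)}\ge20M$ and $(\lambda/2)^{\varepsilon/2}\ge2M$.

*The base.* Let $\mathbb D_2=\{|z|<2\}$. For large $\lambda$ we have $p^{-1}(\mathbb D_2)=U_0\sqcup U_1$, where $U_0$ and $U_1$ lie within $1/(4d)$ of $0$ and $1$ respectively. The maps $p:U_0\to\mathbb D_2$ and $p:U_1\to\mathbb D_2$ are proper, of degrees $1$ and $d-1$.

Since $p'(z)=\lambda(z-1)^{d-2}(d\cdot z-1)$, we have on $(U_0\cup U_1)\setminus\{0\}$
$$|p'(z)|=\lambda_1\,|d\cdot z-1|\,\Big|\frac{p(z)}z\Big|^\kappa,\qquad\tfrac12\le|d\cdot z-1|\le d.\tag{6.1}$$

Let $j=\lceil\varepsilon n\rceil$, and write $z_i=p^i(z)$. Let $W$ be the set of $z\in p^{-n}(\mathbb D_2)$ with $z_0,\dots,z_{j-1}\in U_0$ and $z_{n-1}\in U_1$. Then $W\Subset\mathbb D_2$, and $p^n:W\to\mathbb D_2$ is proper of degree $(d-1)d^{n-j-1}$. By Rouché's theorem, $p^n$ has that many fixed points in $W$.

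The cycles of these points avoid the fixed point $0$. By (6.1) they are repelling, hence simple. Since $|p(z)|\ge\lambda|z|/2$ on $U_0$, each of them satisfies $|z_n|=|z_0|\le2(2/\lambda)^j$. As $|z_{n-1}|\ge1/2$, (6.1) gives
$$|p'(z_{n-1})|\le4d\lambda_1(2/\lambda)^{j/2}\le4d\lambda_1(2M)^{-n}.\tag{6.2}$$

*The fibres.* Above each such $z_0$ lie $d^{(k-1)n}$ points of $P_n$, counted with multiplicity. In total these are at least $d^{(k-\varepsilon)n-2}$ points. Let $a$ be one of them, and let $w_i$ be the second coordinate of $f^i(a)$. The orbit is bounded, which forces $|w_i|\le2$. So $c_i:=d\,w_i^{d-1}$ satisfies $|c_i|\le M$.

Put $A_i=(p^i)'(z_0)$. The $(z,w)$-block of $Df^n(a)$ is
$$\begin{pmatrix}A_n&0\\ B&c_0\cdots c_{n-1}\end{pmatrix},\qquad B=\sum_{i=0}^{n-1}A_i\,c_{i+1}\cdots c_{n-1}.$$
Multiplying (6.1) along the orbit gives $|A_{n-1}/A_i|\ge\frac14(\lambda_1/2)^{n-1-i}$. So the last term dominates the sum:
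$$|B|\ge|A_{n-1}|\Big(1-4\sum_{l\ge1}10^{-l}\Big)\ge\tfrac12|A_{n-1}|.$$
If $Df^n(a)$ is invertible, then by (6.2) its inverse has an entry of modulus
$$\frac{|B|}{|A_n|\,|c_0\cdots c_{n-1}|}\ge\frac1{2|p'(z_{n-1})|M^n}\ge\frac{2^n}{8d\lambda_1}.$$

All these points lie in a fixed bounded subset of $\mathbb C^k$, where the Euclidean and Fubini–Study metrics are comparable. So for large $n$ none of them belongs to $P_{n,\gamma}$, whatever $\gamma$ is. Hence
$$1-d^{-kn}|P_{n,\gamma}|\ge d^{-\varepsilon n-2}-2d^{-n}\ge d^{-\varepsilon n-3}$$
for large $n$. ∎
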